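\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\la}{\lambda}

\begin{document}

\title{Height gaps for solutions of ($q$-)difference equations\\
and the P\'olya--Carlson dichotomy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We first show that a sequence of algebraic numbers satisfying a linear
recurrence along an orbit of $x\mapsto qx+h$ either has an explicit closed
form or has large height: of order at least $n$ if $q=1$, and $n^2$ if $q$ is
not a root of unity. For $q=1$ this establishes the gap between $\log n$ and
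$n$ for the coefficients of D-finite series, part of a question of Bell,
Nguyen and Zannier. For the other values of $q$ it gives all possible orders
of growth. One argument, based on truncated $(q,h)$-factorial series, covers
both cases. We then deduce a P\'olya--Carlson dichotomy with no hypothesis on
common denominators.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The problem}

Let $(a_n)$ be a sequence of algebraic numbers which satisfies, for large $n$,
a linear equation with polynomial coefficients of one of two types:
\begin{enumerate}
\item a difference equation $\sum_j p_j(n)a_{n+j}=0$, which amounts to saying
that the series $\sum a_nz^n$ is D-finite;
\item a $q$-difference equation $\sum_j p_j(q^n)a_{n+j}=0$, where $q\neq0$ is
algebraic and is not a root of unity.
\end{enumerate}
The logarithmic Weil height $\hgt(a_n)$ measures the number of digits needed
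to write $a_n$. It is $O(n\log n)$ in the first case and $O(n^2)$ in the
second. In each case simple examples give four orders of growth:
\begin{enumerate}
\item $1$, $1/n$, $\binom{2n}{n}$, $n!$ have heights of order
$1$, $\log n$, $n$, $n\log n$;
\item $1$, $n$, $1/(q^n-1)$, $q^{n^2}$ have heights of order
$1$, $\log n$, $n$, $n^2$.
\end{enumerate}
Bell, Nguyen and Zannier \cite{BNZ1,BNZ2} asked whether the first list is
complete. The corresponding list for Mahler equations was determined by
Adamczewski, Bell and Smertnig \cite{ABS}.

Two kinds of results are known for D-finite series. The first concerns the
lowest gap. The sequence is eventually periodic if it takes finitely many
values \cite{PS}, and more generally if $\hgt(a_n)=o(\log n)$ \cite{BNZ1}. If
the series is irrational, then $\hgt(a_n)\gg\log n$ on a set of positive upper
density \cite{BNZ2}. To our knowledge, nothing so far excluded a growth such
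as $(\log n)^2$ or $\sqrt n$.

The second kind assumes that $\hgt(a_n)=o(n)$ and, in addition, that
$a_0,\dots,a_n$ have a \emph{common} denominator of size $e^{o(n)}$. The series
is then rational, by the method of P\'olya and Carlson \cite{Ca}. This has been
extended to several variables \cite{BCNZ} and to sequences with a sparse set
of uncontrolled indices \cite{BGNS}. The extra hypothesis is needed because a
Hankel determinant mixes many coefficients in each row. It already fails for
$a_n=1/n$. For earlier arithmetic results on the second type of equation, see
\cite{Be2}.

Our starting point is the work of Duval and Roques \cite{DR}. They place both
types of equation in the family attached to the maps $x\mapsto qx+h$. They
write the solutions of a Fuchsian system as $(q,h)$-factorial series
multiplied by characters and logarithms, with one majorant valid for the whole
family. Their aim is confluence, and heights play no part there.

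Here we use an expansion of this shape as a Diophantine approximation. Our
equations need not be Fuchsian, so we cut the series off at an order
proportional to $n$, and we let its coefficients depend on a short interval
$[N,(1+\theta)N]$. The last factorial then makes the error very small, while
the characters and the Newton polynomials have small height on the interval.
We compare these two facts in a determinant each of whose rows contains a
\emph{single} term $a_n$. No common denominator appears. This proves the gap
between $\log n$ and $n$ in the first list, and shows that the second list is
complete. We do not settle the gap between $n$ and $n\log n$ in the first
list. That gap is tied to the old question whether Siegel's definition of
$E$-functions agrees with the strict one.

The other tools are classical. Interpolation determinants come from Laurent
\cite{La} and Bombieri--Pila \cite{BP}. Binomial polynomials are used in
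auxiliary functions as in Waldschmidt's proof of P\'olya's theorem \cite{Wa}.
Lemma~\ref{zeros} is a difference version of Shidlovsky's lemma.
Szemer\'edi's theorem is applied as in B\'ezivin's work on zeros \cite{Be1}.
The construction of a recurrence in Section~\ref{sec4} follows the pattern of
Perelli and Zannier \cite{PZ} (see also \cite{DeR}), with analytic
continuation in place of their congruences.

After fixing notation we state the two theorems. Section~\ref{sec2} contains
the factorial expansion and the estimates that go with it. Sections
\ref{sec3} and \ref{sec4} prove one theorem each.

\subsection{Notation}

Throughout, $\K$ is a number field, and $q\in\K^*$ is \emph{either equal to $1$
or not a root of unity}. For $n\in\Z$ put
$$x_n=[n]_q=\frac{q^n-1}{q-1}\qquad(x_n=n\text{ if }q=1).$$
These points are pairwise distinct and $x_{n+1}=qx_n+1$. Any infinite orbit
$(y_n)$ of $x\mapsto qx+h$ satisfies $y_n=y_0+(y_1-y_0)x_n$, so it is enough
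to consider this one. We set
$$\omega(n)=n\ \text{ if }q=1,\qquad \omega(n)=n^2\ \text{ otherwise},$$
and, for $k\geq0$,
$$\pi_k(n)=x_nx_{n-1}\cdots x_{n-k+1},\qquad
\binom nk_q=\frac{\pi_k(n)}{\pi_k(k)}.$$
Both are polynomials of degree $k$ in $x_n$. The inverse $1/\pi_k(n)$ is the
$(q,1)$-factorial $x^{-[k]_q}$ of \cite{DR} at the point $x=x_{n-k+1}$.

We write $\hgt$ for the absolute logarithmic Weil height \cite{BG}. The height
of a vector $(y_1,\dots,y_L)$ is that of the point $(1:y_1:\dots:y_L)$. All
absolute values extend the usual one or a $p$-adic one on $\Q$. For any of them,
Liouville's inequality reads
\begin{equation}\label{liou}
\bigl|\log|\alpha|\bigr|\leq[\K:\Q]\,\hgt(\alpha)\qquad(\alpha\in\K^*).
\end{equation}
Note that $\hgt(x_n)=o(\omega(n))$.

\begin{defi}
A sequence $a=(a_n)_{n\geq0}$ in $\K$ is \emph{holonomic of order $r$} if there
are $p_0,\dots,p_r\in\K[x]$ with $p_0p_r\neq0$ such that, for all large $n$,
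\begin{equation}\label{rec}
p_0(x_n)a_n+p_1(x_n)a_{n+1}+\dots+p_r(x_n)a_{n+r}=0.
\end{equation}
For $r\geq1$ we then put $H(n)=\max_{0\leq j<r}\hgt(a_{n+j})$.
\end{defi}

By (\ref{rec}), a fixed combination $b_n$ of finitely many terms $a_{n+j}$,
$j\geq0$, with coefficients rational in $x_n$, can be rewritten using
$a_n,\dots,a_{n+r-1}$ only. Hence, for large $n$,
\begin{equation}\label{shift}
\hgt(b_n)\leq rH(n)+O(1+\hgt(x_n)).
\end{equation}

\begin{defi}
A sequence is \emph{elementary} if, for large $n$, it is a finite sum
$$a_n=\sum_i R_i(x_n)\,n^{j_i}\la_i^n,\qquad
R_i\in\Qb(x),\ j_i\geq0,\ \la_i\in\Qb^*.$$
It is \emph{quasi-rational} if, for some $M\geq1$, it is eventually a rational
function of $n$ on each residue class modulo $M$. It is \emph{exceptional} if
either $q=1$ and it is quasi-rational, or $q\neq1$ and it is elementary.
\end{defi}

An exceptional sequence has height $O(\log n)$ if $q=1$, and $O(n)$ otherwise.

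\subsection{The two theorems}

Theorem~\ref{T1} says that every other holonomic sequence has large height
almost everywhere.

\begin{theo}\label{T1}
Let $a$ be holonomic of order $r$ and let $\eta>0$.
\begin{enumerate}
\item If $a$ is not exceptional, there is $c>0$ such that the set of $n$ with
$H(n)\leq c\,\omega(n)$ has upper density at most $\eta$.
\item Suppose that no subsequence $m\mapsto a_{i+dm}$, $0\leq i<d$, is
exceptional (with $q^d$ in place of $q$). Then there is $c>0$ such that the set
of $n$ with $\hgt(a_n)\leq c\,\omega(n)$ has upper density at most $\eta$.
\end{enumerate}
\end{theo}

\begin{coro}\label{C1}
If $\sum a_nz^n\in\Qb[[z]]$ is D-finite, exactly one of the following holds:
\begin{enumerate}
\item $a$ is eventually periodic;
\item $a$ is quasi-rational, $\hgt(a_n)=O(\log n)$, and $\hgt(a_n)\gg\log n$
on an arithmetic progression;
\item $\hgt(a_n)\gg n$ on a set of positive lower density.
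\end{enumerate}
In particular, $\hgt(a_n)=o(n)$ implies $\hgt(a_n)=O(\log n)$.
\end{coro}

\begin{coro}\label{C2}
Let $q\neq1$ and let $a$ be holonomic and not eventually periodic. Then
$0<\limsup\hgt(a_n)/g(n)<\infty$ for one of the functions $g(n)=\log n$, $n$,
$n^2$.
\end{coro}

In the second theorem no recurrence is assumed.

\begin{theo}\label{T2}
Let $\K\subset\mathbb C$, and let $a$ be any sequence in $\K$ with
$\hgt(a_n)=o(n)$. Then either the unit circle is a natural boundary for
$\sum a_nz^n$, or $a$ is quasi-rational.
\end{theo}

The two cases exclude each other, since a quasi-rational sequence has a
D-finite generating series.

\section{Some properties of holonomic sequences}\label{sec2}

In this section $a$ is holonomic of order $r$ and is not eventually zero, so
that $r\geq1$. We enlarge $\K$ when convenient. We fix an absolute value
$|\cdot|$ on $\K$. If $q=1$ we take it archimedean. Otherwise we take it with
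$|q|>1$, which is possible because $\hgt(q)>0$ by Kronecker's theorem. Thus
$|x_n|=n$ in the first case, and $|x_n|\asymp|q|^n$ for $n\geq1$ in the second.
The letter $C$ denotes constants which depend only on $a$, on (\ref{rec}), on
$\K$ and on $|\cdot|$.

\subsection{A maximum principle}

\begin{lem}\label{max}
If $n$ is large and $n\leq m\leq n'$, then
$$|a_m|\leq C^{\,n'-n}\max_{0\leq j<r}\max(|a_{n+j}|,|a_{n'+j}|).$$
\end{lem}

\begin{proof}
Let $j_0$ be the largest index for which $\deg p_{j_0}$ is maximal. The ratio
$p_j(x_n)/p_{j_0}(x_n)$ is bounded if $j<j_0$ and tends to $0$ if $j>j_0$. So
there is $\Lambda\geq1$ such that, for large $n$ and all $j\neq j_0$,
$$|p_j(x_n)/p_{j_0}(x_n)|\,\Lambda^{j-j_0}\leq 1/(2r).$$
With $b_n=|a_n|\Lambda^{-n}$, equation (\ref{rec}) gives
$b_{n+j_0}\leq\frac12\max_{j\neq j_0}b_{n+j}$. A nonzero maximum of $b$ on
$[n,n'+r-1]$ is therefore attained only among the first $r$ or the last $r$
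points. This gives the bound with $C=\Lambda$.
\end{proof}

\subsection{Iterating the pseudo-derivation}

Let $\partial$ be the operator on series defined by
$\partial z^n=x_nz^{n-1}$. It satisfies
$\partial(uv)=u(qz)\,\partial v+(\partial u)\,v$.

Put $f=\sum_{n\geq0}a_nz^n$, and $a_n=0$ for $n<0$. Then (\ref{rec}) fails for
finitely many $n\in\Z$ at most. If $p\neq0$ is a polynomial vanishing at the
corresponding points $x_n$, the nonzero operator
$p(z\partial)\sum_jp_j(z\partial)z^{-j}$ kills $f$. We rewrite it as a
polynomial in $\partial$, of degree $d\geq1$ say, with coefficients on the
left, and we multiply by a power of $z$. For the column
$Y=(f,\partial f,\dots,\partial^{d-1}f)$ this gives
$$Q\,\partial Y=BY,\qquad 0\neq Q\in\K[z],\quad B\in M_d(\K[z]).$$
Let $\kappa\geq1$ be an integer bounding the degrees of $Q$ and $B$. Set
$$Q_k(z)=Q(z)Q(qz)\cdots Q(q^{k-1}z).$$
For a polynomial matrix, $\|\cdot\|$ denotes the sum of the absolute values of
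all the coefficients of all the entries.

\begin{lem}\label{iter}
For $k\geq1$ we have $Q_k\,\partial^kY=B_kY$, where $B_k$ is a polynomial
matrix of degree at most $\kappa k$. Moreover $\|B_k\|\leq C^kk!$ if $q=1$, and
$\|B_k\|\leq e^{Ck^2}$ otherwise.
\end{lem}

\begin{proof}
Write $Q=\sum c_iz^i$ and $S_k=\sum_{i\geq1}c_ix_{ki}z^{i-1}$. Then
$Q(z)Q_k(qz)=Q_{k+1}$ and $Q\,\partial Q_k=S_kQ_k$. Apply $\partial$ to the
relation of rank $k$ and multiply by $Q$. We obtain the relation of rank $k+1$
with
$$B_{k+1}=B_k(qz)B+Q\,\partial B_k-S_kB_k,\qquad B_1=B.$$
The degree bound follows, and so does
$$\|B_{k+1}\|\leq
C\Bigl(|q|^{\kappa k}+\max_{0\leq i\leq\kappa k}|x_i|\Bigr)\|B_k\|.$$
The factor is at most $C(k+1)$ if $q=1$, and at most $C|q|^{\kappa k}$
otherwise.
\end{proof}

\subsection{Characters and truncated factorial series}

Write $Q=z^\nu\widetilde Q$ with
$\widetilde Q=\widetilde Q(0)\prod(1-\la z)$, where $\widetilde Q(0)$ and all
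the $\la$ are in $\K^*$. We define \emph{characters}
$\chi_1,\dots,\chi_\rho$, with $\rho\geq0$, as follows.
\begin{enumerate}
\item If $q=1$, they are the sequences $\la^n$, one for each distinct $\la$.
\item If $q\neq1$, group the $\la$ into classes modulo $q^{\Z}$. In each class
choose $\la_0$ such that the others are $\la_0q^i$ with $i\geq0$. The
characters are the sequences $n^j\la_0^n$, $0\leq j<\kappa$.
\end{enumerate}
Sequences $n^j\mu^n$ with distinct pairs $(j,\mu)$ are linearly independent,
even for large $n$ only. Hence no nontrivial combination of the $\chi_i$ with
coefficients polynomial in $x_n$ is eventually zero.

The size of the factorial of order $k$ will be measured by
$$\gamma(N,k)=k\log(N/k)\ \text{ if }q=1,\qquad
\gamma(N,k)=kN\log|q|\ \text{ otherwise}.$$

\begin{prop}\label{approx}
There is an integer $C_1\geq1$ with the following property. Let $N$ be large
and let $1\leq k\leq W\leq N/C_1$. Let $J\subset[N,N+W]$ be an interval of
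integers, and let $A$ be the maximum of $|a_m|$ over the $m$ at distance at
most $C_1k$ from $J$. Then there are $u_1,\dots,u_\rho\in\K[x]$, of degree less
than $C_1k$, such that for all $n\in J$,
$$\Bigl|a_n-\sum_{i=1}^\rho\frac{u_i(x_n)}{\pi_k(n)}\,\chi_i(n)\Bigr|
\leq A\,|x_N|^C\exp\bigl(C\omega(W)-\gamma(N,k)\bigr).$$
\end{prop}

Each quotient $u_i(x_n)/\pi_k(n)$ is a polynomial plus a $(q,1)$-factorial
series in $x_{n-k+1}$ cut off at order $k$.

\begin{proof}
Put $b_n=\pi_k(n)a_n$ and
$\widetilde Q_k(z)=\prod_{i<k}\widetilde Q(q^iz)$. We have
$z^k\partial^kf=\sum b_nz^n$. The first row of Lemma~\ref{iter} gives
$$\widetilde Q_k(z)\sum_nb_nz^n
=q^{-\nu k(k-1)/2}z^{k-\nu k}(B_kY)_1=:\sum_ng_nz^n.$$
The coefficient $g_n$ is a combination of numbers $\pi_i(m)a_m$ with $i<d$ and
$|m-n|\leq(\kappa+1)k+d$. The sum of the absolute values of the weights is at
most $\|B_k\|$. Take $C_1\geq\kappa+1+d$. For $n\in J$ these $m$ are at most
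$3N$, so that
$$|g_n|\leq\|B_k\|\,A\,|x_N|^C\qquad(n\in J).$$

Let $n_0=\min J$. Let $E$ be the solution of the homogeneous recurrence with
constant coefficients defined by $\widetilde Q_k$ which agrees with $b$ at the
$\deg\widetilde Q_k$ integers preceding $n_0$. Then
\begin{equation}\label{green}
\sum_{n\geq n_0}(b_n-E(n))z^n
=\frac1{\widetilde Q_k(z)}\sum_{n\geq n_0}g_nz^n.
\end{equation}
The characteristic roots of this recurrence are the numbers $\la q^i$ with
$0\leq i<k$. Their multiplicities are at most $\kappa k$ if $q=1$, and at most
$\kappa$ otherwise. Since $q^n=1+(q-1)x_n$, in both cases
$E(n)=\sum u_i(x_n)\chi_i(n)$ with $\deg u_i<C_1k$, after increasing $C_1$.

For $m\leq W$, the coefficient of $z^m$ in $1/\widetilde Q_k$ has absolute
value at most
$$|\widetilde Q(0)|^{-k}\binom{m+\kappa k}{m}(C|q|^k)^m\leq e^{C\omega(W)}.$$
So (\ref{green}) gives
$|b_n-E(n)|\leq e^{C\omega(W)}\|B_k\|\,A\,|x_N|^C$ on $J$.

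It remains to divide by $\pi_k(n)$. If $q=1$, then
$\pi_k(n)=k!\binom nk\geq k!\,(N/k)^k$. Otherwise
$|\pi_k(n)|\geq e^{-Ck^2}|q|^{kN}$. In both cases Lemma~\ref{iter} shows that
$\|B_k\|/|\pi_k(n)|\leq\exp(C\omega(k)-\gamma(N,k))$.
\end{proof}

\subsection{Zeros}

Put $s=r+\rho$.

\begin{lem}\label{zeros}
Suppose that $a$ is not elementary. There is $n_1$ with the following property.
Let $u_0,\dots,u_\rho\in\K[x]$ have degree less than $D$ and be not all zero,
and put
$$F(n)=u_0(x_n)a_n+\sum_{i=1}^\rho u_i(x_n)\chi_i(n).$$
Then at most $sD+C$ integers $n\geq n_1$ satisfy
$F(n)=\dots=F(n+s-1)=0$.
\end{lem}

\begin{proof}
The sequence $F$ is not eventually zero. If $u_0\neq0$, this is because $a$ is
not elementary. If $u_0=0$, it is the independence of the characters.

The column $w(n)=(a_n,\dots,a_{n+r-1},\chi_1(n),\dots,\chi_\rho(n))$ satisfies
$$w(n+1)=G(x_n)w(n),\qquad G\in GL_s(\K(x)).$$
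Choose $n_1$ such that, for $n\geq n_1$, this relation holds and $G$ is regular
and invertible at $x_n$. For a row $y\in\K(x)^s$ put $\phi(y)=y(qx+1)G(x)$.
Write $F(n)=u(x_n)w(n)$, where $u$ is a row of polynomials. Then
$F(n+j)=\phi^j(u)(x_n)\,w(n)$ for $n\geq n_1$.

Let $U$ be the $\K(x)$-span of the rows $\phi^j(u)$ and let $t\leq s$ be its
dimension. It is stable under $\phi$ and has the basis
$u,\dots,\phi^{t-1}(u)$. Let $U_n\subset\K^s$ be the set of values at $x_n$ of
the elements of $U$ which are regular there. It has dimension $t$, because
these elements form a direct summand of rank $t$ over the local ring at $x_n$.

For $n\geq n_1$, stability gives $U_{n+1}G(x_n)\subset U_n$, and equality holds
by dimension. Hence $U_{n+1}w(n+1)=U_nw(n)$. If this set were $\{0\}$ for one
$n\geq n_1$, it would be so for all of them, and $F$ would be eventually zero.
Thus $U_nw(n)\neq\{0\}$ for every $n\geq n_1$.

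Choose a nonzero $t\times t$ minor of the rows $u,\dots,\phi^{t-1}(u)$. Each of
these rows is obtained from $u$ by an affine substitution and multiplication by
a fixed rational matrix. So the numerator of the minor has degree at most
$sD+C$. If $n\geq n_1$ and $x_n$ is not one of its roots, the values of the rows
span $U_n$. Then $F(n),\dots,F(n+t-1)$ are not all zero.
\end{proof}

\section{Proof of Theorem 1}\label{sec3}

We treat elementary sequences directly, and all the others by means of a
determinant.

\subsection{The case of an elementary sequence}

This case only arises for $q=1$.

\begin{lem}\label{elem}
Let $q=1$ and let $a$ be holonomic of order $r\geq1$. Suppose that
$a_n=\sum_\la R_\la(n)\la^n$ for large $n$, with distinct $\la\in\Qb^*$ and
nonzero $R_\la\in\Qb(x)$. Then, for each $\la$,
$$n\hgt(\la)\leq rH(n)+O(\log n).$$
\end{lem}

\begin{proof}
Let $t$ be the number of terms. The square matrix with entries
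$\la^jR_\la(x+j)/R_\la(x)$, $0\leq j<t$, tends to a Vandermonde matrix as
$x\to\infty$. It is therefore invertible over $\Qb(x)$. So $\la^n$ is a
combination of $a_n,\dots,a_{n+t-1}$ with coefficients rational in $n$, and
(\ref{shift}) applies.
\end{proof}

If $a$ is elementary but not quasi-rational, some $\la$ is not a root of unity.
Then $\hgt(\la)>0$, and $H(n)\gg n$ for all large $n$.

\subsection{The interpolation determinant}

\begin{lem}\label{det}
Let $M=M_0+M_1$ be $L\times L$ matrices over $\K$, and let
$0<\varepsilon\leq1$. Suppose that the entries of $M$ are bounded by $Z$, that
those of $M_1$ are bounded by $\varepsilon Z$, and that $M_0$ has rank at most
$L-t$. Then $|\det M|\leq L!\,(4Z)^L\varepsilon^t$.
\end{lem}

\begin{proof}
Expand $\det(M_0+M_1)$ by multilinearity into $2^L$ determinants. A nonzero one
takes at least $t$ columns from $M_1$. The entries of $M_0$ are bounded by
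$2Z$.
\end{proof}

\begin{prop}\label{window}
Let $a$ be holonomic and not elementary, and let $0<\eta<1$. There are
$\theta\in(0,1)$ and $c>0$ such that, for all large $N$, with
$W=\lfloor\theta N\rfloor$, the interval $[N,N+W)$ contains at most $\eta W$
integers $n$ with $H(n)\leq c\,\omega(n)$.
\end{prop}

\begin{proof}
Let $\theta<1/C_1$, to be chosen at the end, and put $c=\theta^2/8$. The
constants $C$ below do not depend on $\eta$ or $\theta$, but the meaning of
``$N$ large'' may. Call $n\in[N,N+W)$ \emph{good} if
$H(n)\leq c\,\omega(n)$. For large $N$ a good $n$ satisfies
$H(n)\leq\omega(W)$, and any quantity which is $o(\omega(N))$ is at most
$\omega(W)$.

Suppose that there are more than $\eta W$ good integers. Set
$$D=\Bigl\lfloor\frac{\eta W}{4s}\Bigr\rfloor,\qquad
k=\Bigl\lfloor\frac{D}{2(\rho+1)C_1}\Bigr\rfloor,\qquad L=(\rho+1)D,$$
and write $\gamma=\gamma(N,k)$.

\medskip
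\noindent\textsl{Choice of the points.}
Let $n_-$ and $n_+$ be the smallest and the largest good integer. By
Lemma~\ref{max} and (\ref{liou}), we have $|a_m|\leq e^{C\omega(W)}$ on
$[n_-,n_+]$. Put $J=[n_-+C_1k,\,n_+-C_1k]$. Proposition~\ref{approx} gives
$E(n)=\sum u_i(x_n)\chi_i(n)$, with $\deg u_i<C_1k$, such that
\begin{equation}\label{err}
|a_n-E(n)/\pi_k(n)|\leq e^{C\omega(W)-\gamma}\qquad(n\in J).
\end{equation}
Let $\mathcal G$ be the set of good $n$ with $[n,n+s-1]\subset J$. For large
$N$,
$$\#\mathcal G\geq\eta W-2C_1k-s\geq\tfrac34\eta W-s,$$
which exceeds the bound $sD+C$ of Lemma~\ref{zeros}. Put
$\mathcal R=\mathcal G+\{0,\dots,s-1\}\subset J$. By (\ref{shift}), we have
$\hgt(a_n)\leq C\omega(W)$ for $n\in\mathcal R$.

\medskip
\noindent\textsl{A nonzero determinant.}
Write $\chi_i(n)=n^{j_i}\la_i^n$. Consider the matrix with rows indexed by
$n\in\mathcal R$ and with the $L$ columns
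$$\binom{n-N}{\ell}_q\,a_n,\qquad
\binom{n-N}{\ell}_q\,n^{j_i}\la_i^{\,n-N}
\qquad(0\leq\ell<D,\ 1\leq i\leq\rho).$$
Since $x_n=x_N+q^Nx_{n-N}$, the binomial is a polynomial of exact degree $\ell$
in $x_n$. A linear relation between the columns would thus give a sequence $F$
as in Lemma~\ref{zeros} which vanishes on $\mathcal R$. This is impossible,
given the size of $\mathcal G$. So some $L$ rows form a matrix $M$ with
$\det M\neq0$.

\medskip
\noindent\textsl{Arithmetic part.}
For $0\leq m\leq W$, the Gaussian binomial $\binom m\ell_q$ is a polynomial in
$q$ of degree at most $W^2$. Its coefficients are nonnegative integers with sum
at most $2^W$. The vector of these binomials therefore has height at most
$$W\log2+W^2\hgt(q)\leq C\omega(W).$$
The row of index $n$ consists of the products of these binomials with $a_n$ and
with the $\rho$ numbers $n^{j_i}\la_i^{n-N}$. So it has height at most
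$C\omega(W)$. Hence
$$\hgt(\det M)\leq\log L!+CL\omega(W)\leq CL\omega(W),$$
and (\ref{liou}) gives
\begin{equation}\label{low}
\log|\det M|\geq-CL\omega(W).
\end{equation}
It also shows that the binomials and the entries of $M$ are bounded by
$e^{C\omega(W)}$.

\medskip
\noindent\textsl{Analytic part.}
Let $M_0$ be obtained from $M$ by replacing $a_n$ with $E(n)/\pi_k(n)$. By
(\ref{err}), the entries of $M-M_0$ are bounded by $e^{C\omega(W)-\gamma}$.
Every column of $M_0$, as a function of $n$, has the form
$$\frac1{\pi_k(n)}\sum_{i=1}^\rho v_i(x_n)\chi_i(n),\qquad
\deg v_i<D+C_1k.$$
So the rank of $M_0$ is at most $\rho(D+C_1k)\leq L-D/2$. Lemma~\ref{det} with
$\varepsilon=e^{-\gamma}$ gives
\begin{equation}\label{up}
\log|\det M|\leq CL\omega(W)-\gamma D/2.
\end{equation}

\medskip
\noindent\textsl{Conclusion.}
Since $L=(\rho+1)D$, inequalities (\ref{low}) and (\ref{up}) give
$\gamma\leq C\omega(W)$. On the other hand $\eta W/C\leq k\leq W\leq\theta N$
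for large $N$, so that
$$\frac{\gamma}{\omega(W)}\geq\frac\eta C\log\frac1\theta\ \text{ if }q=1,
\qquad
\frac{\gamma}{\omega(W)}\geq\frac{\eta\log|q|}{C\theta}\ \text{ otherwise}.$$
For $\theta$ small enough in terms of $\eta$, this is a contradiction.
\end{proof}

\subsection{End of the proof of Theorem 1}

\noindent\textsl{First assertion.}
Lemma~\ref{elem} covers elementary sequences which are not exceptional. If $a$
is not elementary, cut the large integers into consecutive intervals
$[N,N+\lfloor\theta N\rfloor)$. Those which meet $[0,X]$ have total length at
most $2X$. By Proposition~\ref{window}, the set where $H(n)\leq c\,\omega(n)$
has upper density at most $2\eta$, and $\eta$ is arbitrary.

\medskip
\noindent\textsl{Second assertion.}
The $r+1$ sequences $n\mapsto a_{n+dj}$, $0\leq j\leq r$, are linearly dependent
over $\K(x_n)$ for large $n$. Also $x_{i+dm}$ is an affine function of
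$[m]_{q^d}$. So each subsequence $m\mapsto a_{i+dm}$ is holonomic for $q^d$, of
order at most $r$.

By Szemer\'edi's theorem \cite{Sz} there is $\ell$ such that, among $\ell$
consecutive integers, any set of at least $\eta\ell/2$ contains an arithmetic
progression of length $r$. Suppose that
$$S=\{n:\hgt(a_n)\leq c\,\omega(n)\}$$
has upper density greater than $\eta$. Cut the integers into blocks of length
$\ell$. The blocks containing at least $\eta\ell/2$ elements of $S$ have upper
density at least $\eta/2$ among all blocks. Hence, for one of the at most
$\ell^2$ pairs $0\leq i<d\leq\ell$, the set of $m$ such that
$$i+dm,\ i+d(m+1),\ \dots,\ i+d(m+r-1)\in S$$
has upper density at least $\eta/(2\ell^3)$. For large $m$ in this set, the $r$
corresponding terms have height at most $4\ell^2c\,\omega(m)$. Apply the first
assertion, with $\eta/(4\ell^3)$ in place of $\eta$, to each of these finitely
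many subsequences. For small $c$ we get a contradiction. \qed

\begin{proof}[Proof of Corollary~\ref{C1}]
The sequence is holonomic for $q=1$. It lies in a number field, being
determined by its recurrence and finitely many terms. If it is quasi-rational,
case 1 or case 2 holds, because $\hgt(R(n))=\deg R\cdot\log n+O(1)$ for a
rational function $R$. Otherwise Theorem~\ref{T1} gives $H(n)>cn$ on a set of
lower density at least $1/2$. Then $\hgt(a_n)>cn/2$ on a set of lower density
at least $1/(2r)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C2}]
Each step of (\ref{rec}) adds $O(n)$ to the height of
$(a_n,\dots,a_{n+r-1})$, so $\hgt(a_n)=O(n^2)$. If $\hgt(a_n)=o(n^2)$, then $a$
is elementary by Theorem~\ref{T1}, and $\hgt(a_n)=O(n)$.

Suppose next that $\hgt(a_n)=o(n)$. Expand the rational functions in the
elementary expression of $a$ in powers of $q^{-n}$, for an absolute value with
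$|q|>1$. This gives $a_n=E(n)+O(|q|^{-n})$, where $E$ is a finite combination of
sequences $n^j\mu^n$ with algebraic data. Apply to $a$ a nonzero recurrence
operator with constant algebraic coefficients which kills $E$. The result lies
in a number field, has height $o(n)$ and is $O(|q|^{-n})$. By (\ref{liou}) it
is eventually zero. So $a$ has a D-finite generating series, and
Corollary~\ref{C1} finishes the proof.
\end{proof}

\section{Proof of Theorem 2}\label{sec4}

Here $q=1$ and $|\cdot|$ is the usual absolute value on $\mathbb C$. By
(\ref{liou}), the series $f=\sum a_nz^n$ converges in the unit disc. Suppose
that it extends holomorphically to a neighbourhood of some point of the unit
circle. We shall construct a recurrence for $a$, and then apply
Corollary~\ref{C1}. As before, we work with expressions in which each value
involves only boundedly many terms of the sequence.

\subsection{An estimate from analytic continuation}

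\begin{lem}\label{cont}
There are $C_2>1$ and $\sigma>0$, depending only on $f$, with the following
property. Let
\begin{equation}\label{aux}
F(n)=\sum_{0\leq j<J}\ \sum_{0\leq k<D}c_{jk}\binom nk a_{n+j},
\qquad |c_{jk}|\leq Z.
\end{equation}
If $F(0)=\dots=F(N-1)=0$, then $|F(N)|\leq Z\,C_2^{\,J+D}e^{-\sigma N}$.
\end{lem}

\begin{proof}
The function $g(w)=\sum a_nw^{-n-1}$ is holomorphic outside a compact set
$\mathcal E$, obtained from the closed unit disc by removing a small open disc
centred on the unit circle. The complement of $\mathcal E$ in the sphere is
simply connected and strictly contains $\{|w|>1\}$. By Schwarz's lemma,
$\mathcal E$ has capacity less than $1$. The capacity equals the Chebyshev
constant \cite[\S5.5]{Ra}. So there is a monic polynomial $P_0$, of degree
$\ell\geq1$ say, with $|P_0|\leq1/4$ on $\mathcal E$.

Choose $0<\tau<1$ such that $|P_0|\leq1/2$ within distance $2\tau$ of
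$\mathcal E$. Choose a contour $\Gamma$ surrounding $\mathcal E$, within
distance $\tau$ of it. Then $a_n=\frac1{2\pi i}\int_\Gamma g(w)w^n\,dw$.

Put $m=\lfloor N/\ell\rfloor$ and
$P(w)=w^{N-\ell m}P_0(w)^m=\sum_n\alpha_nw^n$. This polynomial is monic of
degree $N$, so
$$F(N)=\sum_{n\leq N}\alpha_nF(n)
=\sum_{j,k}\frac{c_{jk}}{2\pi i}\int_\Gamma
g(w)\,w^{j+k}\,\frac{P^{(k)}(w)}{k!}\,dw.$$
On $\Gamma$ we have $|w|\leq2$, and Cauchy's inequality gives
$|P^{(k)}(w)|/k!\leq\tau^{-k}3^\ell2^{-m}$. The lemma follows with
$\sigma=(\log2)/\ell$.
\end{proof}

\subsection{Construction of the recurrence}

Let $\delta=[\K:\Q]$. Fix $0<\beta<1/2$ so small that
$\beta'=\beta\log(e/\beta)$ satisfies
\begin{equation}\label{beta}
(4\delta+2)\beta'+\beta\log C_2<\sigma.
\end{equation}
Put $J=\lceil2\delta/\beta\rceil$. For a large integer $N_0$, put
$D=\lceil\beta N_0\rceil$. If $N\geq N_0$, $0\leq n\leq N$ and $k<D$, then
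$k\leq\beta N$, and therefore $\binom nk\leq e^{\beta'N}$.

We look for integers $c_{jk}$, not all zero, such that the sequence (\ref{aux})
vanishes for $0\leq n<N_0$. The equation of index $n$ involves only
$a_n,\dots,a_{n+J-1}$. Since $J$ is fixed, these numbers have a common
denominator $e^{o(N_0)}$, and their conjugates are at most $e^{o(N_0)}$. Clear
the denominator in each equation separately and expand in an integral basis of
$\K$. We obtain $\delta N_0$ equations in $JD\geq2\delta N_0$ unknowns, with
integer coefficients at most $e^{(\beta'+o(1))N_0}$. By Siegel's lemma
\cite[\S2.9]{BG}, for large $N_0$ there is a nonzero solution with
$|c_{jk}|\leq Z=e^{2\beta'N_0}$.

Suppose that $F$ is not identically zero, and let $N\geq N_0$ be the least
integer with $F(N)\neq0$. If $N_0$ is large enough,
$$\hgt(F(N))\leq\log(JDZ)+\beta'N+\sum_{j<J}\hgt(a_{N+j})\leq4\beta'N.$$
So $\log|F(N)|\geq-4\delta\beta'N$ by (\ref{liou}). But Lemma~\ref{cont} gives
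$$\log|F(N)|\leq(2\beta'+\beta\log C_2-\sigma)N+(J+1)\log C_2.$$
For large $N_0$ these two bounds contradict (\ref{beta}).

Hence $F(n)=0$ for all $n$. The polynomials $\binom xk$ are linearly
independent, so this is a nontrivial recurrence with polynomial coefficients,
and $f$ is D-finite. Since $\hgt(a_n)=o(n)$, Corollary~\ref{C1} shows that $a$
is quasi-rational. \qed

\bigskip

We add two comments. For integer coefficients, a quasi-rational sequence is
eventually polynomial on each residue class, and Theorem~\ref{T2} reduces to
the theorem of P\'olya and Carlson. In Theorem~\ref{T1} the constant $c$
depends on $\eta$, and we do not know whether $H(n)\gg\omega(n)$ holds for
\emph{every} large $n$.

Finally, Theorem~\ref{T2} applies to $\sum z^n/b_n$ for any nonzero integers
$b_n$ with $\log|b_n|=o(n)$, however large their least common multiple may be.
For example, let $b_n$ be the $n$-th prime, or the number of partitions of $n$.
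In neither case is $b_n$ asymptotic to a constant multiple of a power of $n$ on
any arithmetic progression. So both series have the unit circle as a natural
boundary.

\end{document}
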